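\documentclass{amsart}

\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem*{theorem*}{Theorem}

\newcommand{\ce}{\mathfrak{C}}
\newcommand{\ind}{\mathrel{\downarrow}}
\newcommand{\rest}{\mathord{\upharpoonright}}
\newcommand{\univ}{\operatorname{univ}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\SOP}{\mathrm{SOP}}
\newcommand{\NSOP}{\mathrm{NSOP}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}

\title{$\SOP_3$ as a dividing line for universal families of models}
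\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

{\let\thefootnote\relax\footnote{AMS 2020 Subject Classification: Primary 03C45. Secondary: 03C55, 03E35.}}

\begin{abstract}
We prove that every $\NSOP_1$ theory is amenable, and that consistently $\SOP_3$ is the exact dividing line for the existence of small universal families.

\begin{theorem*}
Assume $\lambda=\lambda^{<\lambda}>\aleph_0$, $2^\lambda=\lambda^+$ and $\theta=2^{\lambda^+}>\lambda^{++}$. Some $(<\lambda)$-closed $\lambda^+$-c.c.\ forcing makes $2^\lambda=\theta$ and makes the universality number at $\lambda^+$ of each complete theory $T$ with $|T|<\lambda$ equal to:
\begin{itemize}
\item $1$, if $T$ is stable.
\item $\lambda^{++}$, if $T$ is unstable and $\NSOP_3$.
\item $\theta$, if $T$ has $\SOP_3$.
\end{itemize}
\end{theorem*}

The upper and the lower bounds both come from one amalgamation theorem for small types, which is proved with Kim-independence.
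\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{universality number} $\univ(\kappa,T)$ of a complete theory $T$ is the least size of a family of models of $T$ of cardinality $\kappa$ such that every model of $T$ of cardinality $\kappa$ embeds elementarily into a member of the family. It equals $1$ when $2^{<\kappa}=\kappa>|T|$, so it can distinguish between theories only when GCH fails. Shelah \cite{sh175a} and Mekler \cite{mek} showed that universal graphs and related structures can exist in that situation. Kojman and Shelah \cite{ks} used club guessing to show that universal linear orders often cannot.

The basic case is $\kappa=\lambda^+<2^\lambda$ with $\lambda=\lambda^{<\lambda}$. In 1993 Shelah \cite{sh457} found a way to force $\univ(\lambda^+,T)\le\lambda^{++}<2^\lambda$ while preserving club guessing. It applies to triangle-free graphs and to the theory $T_{\mathrm{feq}}$ of parametrized equivalence relations. In 1996 he extended it to all simple theories \cite[\S1]{sh500}. In the same paper he introduced the properties $\SOP_n$ and showed that theories with $\SOP_4$ behave like linear orders. D\v{z}amonja and Shelah gave a general criterion for the method to work \cite{ds614}, and they call a theory \emph{amenable} when a small universal family can be forced in this way \cite{ds710}. Shelah later found $\NSOP_4$ theories that also behave like linear orders \cite{sh1029}.

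This left the problem of locating amenability in the $\SOP_n$ hierarchy. As far as we know, simple theories were the largest class in the hierarchy known to be amenable. The next class is that of $\NSOP_1$ theories. It has an independence theory due to Kaplan and Ramsey \cite{kr1,kr2}, and by theorems of Mutchnik \cite{mut} and Chernikov \cite{che} it coincides with $\NSOP_3$. We show that all these theories are amenable. We also show that in the model we construct no other theory has a small universal family.

\medskip
\textbf{Theorem \ref{main}.} Assume $\lambda=\lambda^{<\lambda}>\aleph_0$, $2^\lambda=\lambda^+$ and $\theta=2^{\lambda^+}>\lambda^{++}$. There is a $(<\lambda)$-closed $\lambda^+$-c.c.\ forcing which forces $2^\lambda=\theta$ and the following for every complete $T$ with $|T|<\lambda$.
\begin{enumerate}
\item If $T$ is stable, then $\univ(\lambda^+,T)=1$.
\item If $T$ is unstable and $\NSOP_3$, then $\univ(\lambda^+,T)=\lambda^{++}$.
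\item If $T$ has $\SOP_3$, then $\univ(\lambda^+,T)=2^\lambda$.
\end{enumerate}

\medskip
\textbf{Corollary \ref{countable}.} It is consistent that a countable complete theory $T$ is $\NSOP_3$ if and only if $\univ(\aleph_2,T)<2^{\aleph_1}$.

\medskip
Clause (3) is a property of our particular model. The generic triangle-free graph has $\SOP_3$, and it has a small universal family after the forcing of \cite{sh457}. For other non-existence results and the question of the right dividing line, see \cite{sh1164}.

Our starting point is the way Grossberg and Mazari-Armida count types \cite[\S5]{gm}, which develops an argument of Shelah presented in \cite{gil}. They bound the size of a family of pairwise inconsistent small types. Fodor's lemma gives many of the types a common base, and type-amalgamation then merges them. Our forcing conditions are small types and an antichain is such a family, so the chain condition follows this pattern.

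Two further ingredients are needed. First, the merged type has to be a condition again, so it must be independent over many bases at once. In simple theories this comes from base monotonicity, which fails for Kim-independence. We replace it by Theorem \ref{cube}, whose proof builds on the sequences of \cite[\S3]{kr2} that are generic over two bases. Second, we amalgamate more than the chain condition requires, namely six conditions arranged in a hexagon. This lets three generic linear orders close a directed triangle in any would-be universal model, which is exactly what $\SOP_3$ forbids.

From \cite{sh457,ds614} we borrow the idea of adding a tree of models, embedding each given model along its own branch, and repeating this $\lambda^{++}$ times. The use of a generic structure to defeat a given model is a familiar argument of Shelah; see \cite{ks}.

Section 2 collects the background. Section 3 proves the amalgamation theorem for Kim-independence. Section 4 extends it to systems of models indexed by a tree. Section 5 defines one step of the forcing and shows how its conditions are amalgamated. Section 6 iterates it and proves Theorem \ref{main}. Section 7 lists some questions.

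\section{Preliminaries}

We assume familiarity with first-order model theory and iterated forcing. All theories are complete and have infinite models.

\begin{hypothesis}
$\lambda$ is an uncountable cardinal with $\lambda^{<\lambda}=\lambda$. A set is \emph{small} if it has cardinality less than $\lambda$.
\end{hypothesis}

\subsection{Strong order properties}

\begin{defin}[\cite{sh500}]
$T$ has $\SOP_3$ if there are a formula $\varphi(x,y)$ and tuples $a_n$ for $n<\omega$ such that $\varphi(a_m,a_n)$ holds whenever $m<n$, and $\varphi(x_0,x_1)\wedge\varphi(x_1,x_2)\wedge\varphi(x_2,x_0)$ is inconsistent.
\end{defin}

The property $\NSOP_1$ will be used only through Facts \ref{collapse} and \ref{kim}.

\begin{fact}[\cite{mut,che}]\label{collapse}
$T$ is $\NSOP_3$ if and only if it is $\NSOP_1$.
\end{fact}

\subsection{Kim-independence}

From here to the end of Section 5, $T$ is an $\NSOP_1$ theory with $|T|<\lambda$ and monster model $\ce$.

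\begin{nota}\
\begin{itemize}
\item A formula $\varphi(x,b)$ \emph{Kim-divides} over a model $K$ if it is inconsistent along a Morley sequence of some global $K$-invariant extension of $\tp(b/K)$.
\item $A\ind_KB$ means that no tuple from $A$ satisfies a formula over $KB$ that Kim-divides over $K$. The base $K$ is always a model.
\item A sequence $(b_k)_k$ is \emph{independent} over $K$ if $b_k\ind_Kb_{<k}$ for every $k$.
\end{itemize}
\end{nota}

The relation $\ind$ is invariant and monotone, and it has finite character. Moreover $A\ind_KK$, and $A\ind_KB$ implies $A\cap B\subseteq K$. The remaining properties that we need come from \cite{kr1,kr2}. See Facts 2.7 and 2.9, Lemmas 2.10 and 3.2, and the main theorem in the arXiv version of \cite{kr2}. Tuples may be infinite.

\begin{fact}\label{kim}
Let $K\preceq K'$ be models.
\begin{enumerate}
\item If $\tp(a/Kb)$ is finitely satisfiable in $K$, then $a\ind_Kb$.
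\item (Symmetry) If $a\ind_Kb$, then $b\ind_Ka$.
\item (Extension) If $a\ind_Kb$, then for every $c$ there is $a'\equiv_{Kb}a$ with $a'\ind_Kbc$.
\item (Type-amalgamation) If $b\ind_Kc$, $a\equiv_Ka'$, $a\ind_Kb$ and $a'\ind_Kc$, then some tuple realizes $\tp(a/Kb)\cup\tp(a'/Kc)$.
\item (Transitivity) If $a\ind_KK'$ and $a\ind_{K'}b$, then $a\ind_KK'b$.
\item (Witnessing) If $(b_k)_{k<\omega}$ is indiscernible and independent over $K$ and $\varphi(x,b_0)$ Kim-divides over $K$, then $\{\varphi(x,b_k):k<\omega\}$ is inconsistent.
\item (Chain condition) If $I=(b_k)_{k<\omega}$ is indiscernible and independent over $K$ and $a\ind_Kb_0$, then there is $a'\equiv_{Kb_0}a$ such that $I$ is $Ka'$-indiscernible and $a'\ind_KI$.
\item If $b\ind_KK'$ and $c\ind_KK'$, then there is $c'\equiv_{K'}c$ such that $bc'\ind_KK'$ and $b\ind_{K'}c'$.
\end{enumerate}
\end{fact}

We use symmetry and monotonicity without mention. The next lemma restates witnessing as a count.

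\begin{lemma}\label{count}
Suppose $\varphi(x,b)$ Kim-divides over $K$. There is $r<\omega$ such that, for every sequence $(b_k)_k$ of realizations of $\tp(b/K)$ that is independent over $K$, no tuple satisfies $\varphi(x,b_k)$ for $r$ values of $k$.
\end{lemma}
\begin{proof}
Among realizations of $\tp(b/K)$, independence is expressed by a partial type over $K$. It says that $\neg\psi(b_{<k},b_k)$ holds whenever $\psi(y,b)$ Kim-divides over $K$. If there were no $r$, compactness and Ramsey's theorem would give an indiscernible independent sequence along which $\varphi$ is consistent. This contradicts witnessing.
\end{proof}

Independence is preserved by the two limit operations that we will use.

\begin{lemma}\label{limits}
Suppose $A_t\ind_{K_t}B_t$ for every $t\in I$.
\begin{enumerate}
\item If $\U$ is an ultrafilter on $I$, then $\prod_\U A_t\ind_{\prod_\U K_t}\prod_\U B_t$ in $\ce^\U$.
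\item If $I$ is an ordinal and the three sequences are increasing, then $\bigcup_tA_t\ind_{\bigcup_tK_t}\bigcup_tB_t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $K^*=\prod_\U K_t$.

(1) Take finite tuples $a=[a_t]$ and $b=[b_t]$ from the two ultraproducts. For each $t$, choose a Morley sequence $(b^n_t)_{n<\omega}$ of a global type finitely satisfiable in $K_t$, with $b^0_t=b_t$. By the chain condition we may take it to be $K_ta_t$-indiscernible. Let $b^n=[b_t^n]$. By \L o\'s's theorem, $(b^n)_n$ is $K^*a$-indiscernible and $\tp(b^n/K^*b^{<n})$ is finitely satisfiable in $K^*$. Witnessing gives $a\ind_{K^*}b$.

(2) Call the unions $A,K,B$, and let $\U$ contain the final segments of $I$. By (1), $A\ind_{K^*}B$. Also $K\preceq K^*$, and $\tp(K^*/AK)$ is finitely satisfiable in $K$, so $A\ind_KK^*$. Transitivity finishes the proof.
\end{proof}

\section{Type-amalgamation over three bases}

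Type-amalgamation glues three models along their pairwise intersections. In this section we show that the gluing can be made independent over all three intersections. We assume that one of the three models is an elementary extension of a pair, which will be the case in our application.

\begin{theorem}\label{cube}
Let $F,G,N$ be models of $T$. Suppose that
\[P=F\cap G,\qquad A=F\cap N,\qquad B=G\cap N,\qquad K=F\cap G\cap N\]
are elementary submodels of those of $F,G,N$ that contain them. Assume that $P\ind_KA$ in $F$, that $A\ind_KB$ in $N$, and that $(P,K)\preceq(G,B)$ as structures with a predicate for the smaller model. Then there are elementary embeddings of $F,G,N$ into $\ce$, agreeing on the intersections, under which
\[F\ind_AN,\qquad G\ind_BN,\qquad F\ind_PG.\]
\end{theorem}
\begin{proof}
We build an $\omega\times\omega$ array of amalgams and show that most entries satisfy any finite part of the conclusion. Assume $F\preceq\ce$.

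\underline{Step 1: Copies of $F$.} We build $\{F_k:k<\omega\}$, with $P_k$ the copy of $P$ in $F_k$, such that:
\begin{enumerate}
\item $F_kP_k\equiv_AFP$.
\item $F_k\ind_AF_{<k}$.
\item $P_{\le k}\ind_KA$.
\end{enumerate}
Let $F_0=F$. Given $F_{<k}$, Fact \ref{kim}(8) yields $P_k\equiv_AP$ with $P_{\le k}\ind_KA$ and $P_k\ind_AP_{<k}$. By extension, we may move $P_k$ over $AP_{<k}$ so that $P_k\ind_AF_{<k}$. Choose $F_k$ as in (1). By extension again, we may move it over $AP_k$ so that (2) holds.

Put $\bar P=\bigcup_kP_k$. Then $\bar P\ind_KA$, and by transitivity $P_k\ind_KP_{<k}$.

\underline{Step 2: Copies of $G$.} As $(P,K)\preceq(G,B)$, there are an ultrafilter $\U$ and an elementary embedding $e:(G,B)\to(P,K)^\U$ extending the diagonal map on $P$. Let $W\preceq\ce$ contain $\bar P$, and let $g_k:P\to P_k$ be the isomorphism given by Step 1. It fixes $K$. Inside $W^\U$, put
\[G_k=g_k^\U[e[G]],\qquad B'=e[B]\subseteq K^\U.\]
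Then $P_k\subseteq G_k$ and $(G_k,B')\preceq(P_k^\U,K^\U)$. So $\tp(K^\U/G_k)$ is finitely satisfiable in $B'$, and $G_k\ind_{B'}K^\U$. Lemma \ref{limits}(1) gives $G_k\ind_{K^\U}G_{<k}$. By transitivity, $(G_k)_k$ is independent over $B'$.

Consider the global type, in variables indexed by $W^\U$, that contains $\varphi(x_{[w_t]},d)$ exactly when $\varphi(w_t,d)$ holds for $\U$-almost all $t$. It extends $\tp(W^\U/W)$. Its restriction to the variables of $B'$ is finitely satisfiable in $K$, and its restriction to those of $G_k$ is finitely satisfiable in $P_k$. Take a Morley sequence of this type over $W$. Let $B^l$ and $G^l_k$ be the copies of $B'$ and $G_k$ in its $l$-th term, and put $\bar B=\bigcup_lB^l$. Then:
\begin{enumerate}
\item[(4)] For each $l$, the sequence $(G_k^l)_k$ is independent over $B^l$.
\item[(5)] For each $k$, the sequence $(G_k^l)_l$ is independent over $P_k$.
\item[(6)] $(B^l)_l$ is indiscernible and independent over $K$, and $\bar B\ind_K\bar P$.
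\end{enumerate}
The last statement holds because $\tp(\bar B/W)$ is finitely satisfiable in $K$.

\underline{Step 3: Copies of $N$.} By (6) and the chain condition, there is $A'\ind_K\bar B$ such that, for every $l$, the type of $A'B^l$ over $K$ is the type of $AB$ over $K$ in $N$. By type-amalgamation, some $A^*$ realizes $\tp(A/\bar P)\cup\tp(A'/\bar B)$.

Apply to all the $F_k$ one automorphism that fixes $\bar P$ and sends $A$ to $A^*$, and keep the names $F_k$ for the images. For each $l$, choose a copy $N^l$ of $N$ in which $A$ and $B$ correspond to $A^*$ and $B^l$. For all $k$ and $l$, the triple $(F_k,G_k^l,N^l)$ gives embeddings of $F,G,N$ that agree on the intersections.

\underline{Step 4: Counting.} The conclusion is a set of requirements of three kinds:
\begin{enumerate}
\item[(a)] A given tuple of $N$ fails a given formula over $F$ that Kim-divides over $A$.
\item[(b)] A given tuple of $N$ fails a given formula over $G$ that Kim-divides over $B$.
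\item[(c)] A given tuple of $F$ fails a given formula over $G$ that Kim-divides over $P$.
\end{enumerate}
Each requirement is a first-order sentence with constants for $F\cup G\cup N$. Take $m$ of them, and let $r$ be a bound from Lemma \ref{count} that works for all $m$ formulas.

By (2) and (4), for each $l$ a requirement of kind (a) or (b) is violated by $(F_k,G_k^l,N^l)$ for fewer than $r$ values of $k$. By (5), for each $k$ a requirement of kind (c) is violated for fewer than $r$ values of $l$. So at most $mrn$ of the pairs $k,l<n$ violate one of the $m$ requirements. When $n>mr$, some pair satisfies all of them. The theorem follows by compactness.
\end{proof}

\section{Systems of models}

In this section we apply Theorem \ref{cube} at every node of a tree.

\begin{hypothesis}\label{treehyp}
$\lhd$ is a tree order on $\lambda^+$ with least element $0$, such that $\mu\lhd\nu$ implies $\mu<\nu$. The set $\B$ consists of branches of order type $\lambda^+$, regarded as subsets of $\lambda^+$.
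\end{hypothesis}

Two distinct branches have bounded intersection. We say that $\nu$ is \emph{$\delta$-minimal} if $\nu\ge\delta$ and all $\lhd$-predecessors of $\nu$ are less than $\delta$. The cones above the $\delta$-minimal nodes partition $\lambda^+\setminus\delta$.

\begin{defin}
A \emph{system above $\nu$} is a family $M=\{M_\mu^-,M_\mu:\nu\unlhd\mu\}$ of models of $T$ such that:
\begin{enumerate}
\item $M_\mu^-\preceq M_\mu$ for every $\mu$, and $M^-_\mu=\bigcup_{\nu\unlhd\mu'\lhd\mu}M_{\mu'}$ for $\mu\ne\nu$.
\item The \emph{layer} $M_\mu\setminus M_\mu^-$ is contained in $\{\mu\}\times\lambda$, and $M_\mu^-$ is disjoint from $\{\mu\}\times\lambda$.
\end{enumerate}
Its \emph{base} is $M_\nu^-$, and its \emph{support} is the set of nodes with non-empty layer. It is \emph{small} if its base, its support and all its layers are small.
\end{defin}

\begin{nota}\
\begin{itemize}
\item For a branch $\eta$, $M[\eta]$ is the union of the models $M_\mu$ with $\mu\in\eta$.
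\item $M\rest\delta$ is obtained by deleting the layers at the nodes $\mu\ge\delta$.
\item If $\nu\unlhd\nu'$, a system $M$ above $\nu$ induces a system above $\nu'$ with base $M^-_{\nu'}$.
\item A single model is identified with the \emph{constant} system that has it as base and has empty support.
\end{itemize}
\end{nota}

\begin{defin}
An \emph{embedding} of a system $P$ into a system $M$ sends the base into the base and each layer into the corresponding layer, and is elementary from $P_\mu$ to $M_\mu$ for every $\mu$. Identifying $P$ with its image, we say that:
\begin{enumerate}
\item $P$ is \emph{strong} in $M$ if $P_\mu\ind_{P_\mu^-}M_\mu^-$ for every $\mu$.
\item $P$ is \emph{tight} in $M$ if $(P_\mu,P_\mu^-)\preceq(M_\mu,M_\mu^-)$ for every $\mu$ in the support of $P$.
\end{enumerate}
\end{defin}

\begin{lemma}\label{strong}\
\begin{enumerate}
\item A composition of strong embeddings is strong.
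\item If $P$ is strong in $M$, both are systems above $0$, $\eta\in\B$ and $\delta<\lambda^+$, then
\[P[\eta]\ind_{(P\rest\delta)[\eta]}(M\rest\delta)[\eta].\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) is transitivity at each node. For (2), let $\nu$ be the $\delta$-minimal node of $\eta$. We show $M_\nu^-\ind_{P_\nu^-}P_\mu$ by induction on $\mu\in\eta\setminus\delta$. The induction hypothesis and finite character give $M_\nu^-\ind_{P_\nu^-}P^-_\mu$. As $P$ is strong and $M_\nu^-\subseteq M_\mu^-$, we have $M_\nu^-\ind_{P^-_\mu}P_\mu$. Now apply transitivity.
\end{proof}

The next lemma extends an independent amalgam of the bases to an amalgam of the systems.

\begin{lemma}\label{amalg}
Let $P,F,G$ be small systems above $\nu$, with $P$ strong in $F$ and tight in $G$. Let $D$ be a small model containing $F_\nu^-$ and $G^-_\nu$ as elementary submodels, disjoint from $\{\mu\}\times\lambda$ for $\nu\unlhd\mu$, and such that $F_\nu^-\ind_{P_\nu^-}G_\nu^-$. Then there is a small system $N$ above $\nu$ with base $D$ such that:
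\begin{enumerate}
\item $F$ is a strong subsystem of $N$.
\item $G$ has a strong embedding into $N$ that fixes $P$ and $G_\nu^-$.
\item Under this embedding, $F_\mu\ind_{P_\mu}G_\mu$ for every $\mu$.
\item The support of $N$ is contained in the union of the supports of $F$ and $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
We define $N_\mu$ and the embedding of $G_\mu$ by recursion on $\lhd$. At the node $\mu$ we are given $N_\mu^-$, in which $F_\mu^-\ind_{P_\mu^-}G^-_\mu$. This is the hypothesis if $\mu=\nu$, and otherwise it follows from (3) at earlier nodes and Lemma \ref{limits}(2). It suffices to amalgamate $F_\mu$, $G_\mu$ and $N_\mu^-$ so that
\begin{equation}\label{three}
F_\mu\ind_{F_\mu^-}N_\mu^-,\qquad G_\mu\ind_{G_\mu^-}N_\mu^-,\qquad F_\mu\ind_{P_\mu}G_\mu.
\end{equation}

\underline{Case 1: $\mu$ is in the support of $P$.} Apply Theorem \ref{cube} to $F_\mu,G_\mu,N_\mu^-$, with $K=P_\mu^-$. Its hypotheses hold because $P$ is strong in $F$ and tight in $G$.

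\underline{Case 2: $P_\mu=P_\mu^-$.} By extension, place $F_\mu$ so that $F_\mu\ind_{F_\mu^-}N_\mu^-$. Then place $G_\mu$ so that $G_\mu\ind_{G_\mu^-}N_\mu^-F_\mu$. From $G_\mu^-\ind_{P_\mu}F_\mu^-$ and $G_\mu^-\ind_{F_\mu^-}F_\mu$, transitivity gives $F_\mu\ind_{P_\mu}G_\mu^-$. A second use of transitivity gives $F_\mu\ind_{P_\mu}G_\mu$.

In both cases let $N_\mu$ be a small model containing the three models. Take $N_\mu=N_\mu^-$ if the layers of $F$ and $G$ at $\mu$ are empty. By (\ref{three}), those two layers are disjoint from $N_\mu^-$. So we can name the new elements by members of $\{\mu\}\times\lambda$ without renaming any element of $F$.
\end{proof}

When we apply Lemma \ref{amalg}, we refer to $(P,F,G,D)$ as the \emph{data}.

\section{Adding a model that embeds many models}

We now define one step of the forcing. The main result of the section is Theorem \ref{columns}.

\begin{hypothesis}
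$C$ is a small model of $T$, disjoint from $\lambda^+\times\lambda$. For each $\eta\in\B$, $H^\eta$ is a system above $0$ with base $C$ and support $\eta$, whose layer at each $\mu\in\eta$ is $\{\mu\}\times\lambda$. We identify $H^\eta$ with the model $H^\eta[\eta]$.
\end{hypothesis}

Given $\eta$, every elementary extension of $C$ of cardinality $\lambda^+$ is isomorphic to a model of this form, as one sees by taking a continuous filtration.

\subsection{The forcing}

\begin{defin}
A set $X\subseteq H^\eta$ is \emph{closed} if it is small, contains $C$, and
\[(X\cap H^\eta_\mu,\;X\cap(H^\eta_\mu)^-)\preceq(H^\eta_\mu,(H^\eta_\mu)^-)\]
for every $\mu$ such that $X$ meets the layer at $\mu$.
\end{defin}

A closed set is a small system with $X[\eta]=X$. The set $C$ is closed. If $X$ is closed, so is $X\rest\delta$, and the union of a small chain of closed sets is closed. If $X\subseteq Y$ are closed, then $X$ is tight in $Y$. Finally, every small set lies in a closed set. To see this, take a small elementary submodel containing it and $C$ in the expansion of $H^\eta$ by the preorder that compares layers.

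\begin{defin}
A condition in $\QQ$ is a pair $q=(M,(f_\eta)_{\eta\in s})$ such that:
\begin{enumerate}
\item $M$ is a small system above $0$ with base $C$.
\item $s$ is a small subset of $\B$.
\item $f_\eta$ is a strong embedding of a closed set $X_\eta\subseteq H^\eta$ into $M$, and it fixes $C$.
\end{enumerate}
A condition $q'$ extends $q$ if $M_\mu\preceq M'_\mu$ for every $\mu$, $s\subseteq s'$, and $f_\eta\subseteq f'_\eta$ for every $\eta\in s$.
\end{defin}

By Lemma \ref{limits}(2), the union of a decreasing sequence of fewer than $\lambda$ conditions is a condition. Once a subset of $H^\eta$ has been embedded, we use the same letter for its image.

\begin{lemma}\label{dense}
Let $q\in\QQ$, let $\eta\in s$, and let $Y\supseteq X_\eta$ be closed. There is an extension $q'$ of $q$ with $\dom(f'_\eta)=Y$ and $Y\ind_{X_\eta}M[\eta]$. The other embeddings are unchanged, and the support of $M'$ is contained in the union of those of $M$ and $Y$.
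\end{lemma}
\begin{proof}
Apply Lemma \ref{amalg} above $0$ to the data $(X_\eta,M,Y,C)$. The other embeddings remain strong by Lemma \ref{strong}(1).
\end{proof}

\begin{cor}\label{embed}
If $\QQ$ preserves $\lambda^+$, then it adds a model of $T$ of cardinality $\lambda^+$ into which every $H^\eta$ embeds elementarily.
\end{cor}
\begin{proof}
Any $\eta$ can be added to $s$ by letting $f_\eta$ be the identity on $C$. So by Lemma \ref{dense} a generic filter gives a system $U$ and elementary embeddings of $H^\eta$ into $U[\eta]$ for all $\eta\in\B$.

Build an elementary chain of models of size at most $\lambda$, by recursion on $\mu<\lambda^+$. At step $\mu$, amalgamate $U_\mu$ over $U^-_\mu$ with the model built so far. This is possible because the predecessors of $\mu$ have already been treated. Every $U[\eta]$ embeds elementarily into the union of the chain.
\end{proof}

\subsection{Amalgamating conditions}

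For the chain condition it would be enough to amalgamate two conditions. The third one is needed for the theories with $\SOP_3$.

\begin{theorem}\label{columns}
Let $\delta_1<\delta_2<\delta_3<\lambda^+$, and let $p^c=(M^c,(f^c_\eta)_{\eta\in s^c})$ be conditions for $c=1,2,3$. Assume:
\begin{enumerate}
\item[(a)] The support of $M^1$ is contained in $\delta_2$, and that of $M^2$ in $\delta_3$. There is a system $R$ with support contained in $\delta_1$ such that $M^c\rest\delta_c=R$ for every $c$.
\item[(b)] If $c\ne d$ and $\eta\in s^c\cap s^d$, then $f^c_\eta\rest\delta_c=f^d_\eta\rest\delta_d$.
\item[(c)] If $c\neq d$ and $\eta,\rho$ are distinct members of $s^c\cap s^d$, then $\eta\cap\rho\subseteq\delta_1$.
\end{enumerate}
Then $p^1,p^2,p^3$ have a common extension.
\end{theorem}
\begin{proof}
Let $X^c_\eta=\dom(f^c_\eta)$. By (b), the set $Z_\eta=X_\eta^c\rest\delta_c$ and its embedding into $R$ do not depend on $c$. Let $J_{12},J_{13},J_{23},J_{123}$ be the sets of branches that belong to $s^c$ for exactly the indicated values of $c$. For $\eta$ in one of these four sets, fix a closed $Y_\eta$ containing all the $X^c_\eta$. If $\eta\in J_{12}$, take its support inside $\delta_3$.

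We build conditions $q_1,\dots,q_5$, each extending the previous one, and write $N^j$ for the system of $q_j$. Throughout, Lemma \ref{strong}(1) shows that embeddings which we do not enlarge stay strong.

\underline{Step 1: Below $\delta_2$.} Add to $p^1$ the embeddings of $Z_\eta$ for $\eta\in(s^2\cup s^3)\setminus s^1$. This is a condition, since $M^1\rest\delta_1=R$. For each $\eta\in J_{12}\cup J_{13}\cup J_{123}$ in turn, use Lemma \ref{dense} to enlarge the domain $X_\eta^1$ to $Y_\eta\rest\delta_2$. Take unions at limit stages. Call the result $q_1$; its support is contained in $\delta_2$.

For these $\eta$, Lemma \ref{strong}(2) gives $X^1_\eta\ind_{Z_\eta}R[\eta]$, and Lemma \ref{dense} gives $Y_\eta\rest\delta_2\ind_{X^1_\eta}R[\eta]$. By transitivity,
\begin{equation}\label{e1}
Y_\eta\rest\delta_2\ind_{Z_\eta}R[\eta].
\end{equation}

\underline{Step 2: Attaching $p^2$.} Let $\nu$ be $\delta_2$-minimal, and let $D=(N^1)^-_\nu$. By (c), at most one $\eta\in J_{12}\cup J_{123}$ contains $\nu$. If there is one, apply Lemma \ref{amalg} above $\nu$ to the data
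\[(X^2_\eta,\;M^2,\;Y_\eta\rest\delta_3,\;D).\]
The required independence of the bases is (\ref{e1}). If there is none, use the data $(C,M^2,C,D)$.

Only a small number of cones receive new elements. Together with $q_1$, the results form a condition $q_2$ that extends $p^2$ and has support inside $\delta_3$. In $q_2$, the embedding of $\eta\in J_{12}\cup J_{123}$ has domain $Y_\eta\rest\delta_3$. The embedding of any other $\eta\in s^2$ is $f^2_\eta$.

\underline{Step 3: The branches in $J_{13}$.} Let $\eta\in J_{13}$, let $\nu$ be its $\delta_2$-minimal node, and put $D_\eta=(N^2\rest\delta_2)[\eta]$. By (c), different $\eta$ give different $\nu$. Apply Lemma \ref{amalg} above $\nu$ to the data
\[(Y_\eta\rest\delta_2,\;D_\eta,\;Y_\eta\rest\delta_3,\;D_\eta),\]
whose first two systems are constant. We get a system $L^\eta$ with base $D_\eta$ in which $Y_\eta\rest\delta_3$ is strong. Apply the lemma again, to $(D_\eta,N^2,L^\eta,D_\eta)$, and replace the part of $N^2$ above $\nu$ by the result.

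Doing this for all $\eta\in J_{13}$ gives $q_3$, in which the embedding of each such $\eta$ has domain $Y_\eta\rest\delta_3$. Let $L_\eta\preceq N^3[\eta]$ be the image of $L^\eta[\eta]$. It contains $D_\eta$ and $Y_\eta\rest\delta_3$. By Lemma \ref{amalg}(3),
\begin{equation}\label{e2}
N^2[\eta]\ind_{D_\eta}L_\eta.
\end{equation}

\underline{Step 4: The branches in $J_{23}$.} For each $\rho\in J_{23}$ in turn, use Lemma \ref{dense} to enlarge the domain $X^2_\rho$ to $Y_\rho\rest\delta_3$. The result $q_4$ has support inside $\delta_3$, and
\begin{equation}\label{e3}
Y_\rho\rest\delta_3\ind_{X^2_\rho}N^3[\rho].
\end{equation}

\underline{Step 5: Attaching $p^3$.} Let $\nu$ be $\delta_3$-minimal, and let $D=(N^4)^-_\nu$. By (c), at most one $\eta\in J_{13}\cup J_{123}$ and at most one $\rho\in J_{23}$ contain $\nu$. If both exist, then $\eta\in J_{13}$, again by (c). Define
\[
L=\begin{cases}
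L_\eta&\text{if }\eta\text{ exists and }\eta\in J_{13},\\
D&\text{if }\eta\text{ exists and }\eta\in J_{123},\\
R_\nu^-&\text{if there is no }\eta.
\end{cases}
\]
In each case $R_\nu^-\preceq L\preceq D$, and $L$ contains $Y_\eta\rest\delta_3$ if $\eta$ exists. We claim that, whenever the branch in question exists,
\begin{equation}\label{e4}
Y_\eta\rest\delta_3\ind_{Z_\eta}R^-_\nu\qquad\text{and}\qquad Y_\rho\rest\delta_3\ind_{Z_\rho}L.
\end{equation}

For the first statement, note that $R_\nu^-=R[\eta]$. Lemma \ref{strong}(2), applied in $q_4$, gives $Y_\eta\rest\delta_3\ind_{Y_\eta\rest\delta_2}R[\eta]$. Combine this with (\ref{e1}).

For the second, Lemma \ref{strong}(2), applied in $q_2$, gives
\[X^2_\rho\ind_{Z_\rho}(N^2\rest\delta_2)[\rho].\]
If there is no $\eta$, this already yields $X^2_\rho\ind_{Z_\rho}L$. Otherwise $\eta\cap\delta_3=\rho\cap\delta_3$, so the right-hand side is $D_\eta$ and $X^2_\rho\subseteq N^2[\eta]$. Then (\ref{e2}) and transitivity yield $X^2_\rho\ind_{Z_\rho}L$. In both cases $L\subseteq N^3[\rho]$, so (\ref{e3}) and transitivity prove the claim.

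Now apply Lemma \ref{amalg} twice above $\nu$. First use the data $(X^3_\eta,M^3,Y_\eta,L)$, and call the resulting system $F$. It has base $L$, and $X^3_\rho$ is strong in it above $\nu$ because $M^3$ is. Then use the data $(X^3_\rho,F,Y_\rho,D)$. The independence hypotheses are the two parts of (\ref{e4}). If $\eta$ or $\rho$ does not exist, use the constant system $C$ in place of its two entries.

The final system has base $D$, and $M^3$, $Y_\eta$ and $Y_\rho$ are strong in it above $\nu$. Do this for every $\delta_3$-minimal $\nu$, and use $f^3_\sigma$ for the remaining branches $\sigma\in s^3$. We obtain a condition $q_5$ that extends both $q_4$ and $p^3$.
\end{proof}

\section{The universality numbers}

In this section we iterate the forcing of Section 5, adding generic linear orders along the way, and we compute the universality numbers in the extension.

\begin{hypothesis}
In the ground model $V$, $2^\lambda=\lambda^+$ and $\theta=2^{\lambda^+}>\lambda^{++}$.
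\end{hypothesis}

The tree ${}^{<\lambda^+}2$ has $\lambda^+$ nodes, and each node has at most $\lambda$ predecessors. So it has a copy as in Hypothesis \ref{treehyp} with $|\B|=\theta$. We fix this tree and this $\B$.

\subsection{The iteration}

We define an iteration $(\PP_\zeta)_{\zeta\le\lambda^{++}}$ with small supports, and put $\PP=\PP_{\lambda^{++}}$.

\begin{itemize}
\item At an even stage $\zeta$, a condition assigns to a small set of indices $i<\theta$ a linear order on a small subset of $\lambda^+$. Conditions are ordered by extension. This stage adds linear orders $<_{\zeta,i}$ on $\lambda^+$ for $i<\theta$.
\item At an odd stage $\zeta$, we force with $\QQ$ for an $\NSOP_1$ theory $T_\zeta\in V$ of small cardinality and a small model $C_\zeta\in V$ of $T_\zeta$. We choose names for the models $H^\eta$ so that, in the extension by $\PP_\zeta$, every elementary extension of $C_\zeta$ of cardinality $\lambda^+$ is isomorphic to one of them.
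\end{itemize}
Up to renaming symbols there are at most $\lambda$ such theories. We arrange that each of them occurs at unboundedly many stages. The names exist by Corollary \ref{cc}, which is proved by induction along with the definition.

No small sets of ground model objects are added, so we take the values of conditions in $V$. Thus $p(\zeta)\in V$, and $p\rest\zeta$ forces that $p(\zeta)$ is a condition of stage $\zeta$. The union of a decreasing sequence of fewer than $\lambda$ conditions is a condition, and $|\PP|=\theta$.

\begin{nota}
We regard $p\in\PP$ as a function on a small set $\dom(p)$ of \emph{coordinates}:
\begin{itemize}
\item For odd $\zeta$, the coordinate $\zeta$ carries a system, and $(\zeta,\eta)$ carries an embedding $f_\eta$.
\item For even $\zeta$, the coordinate $(\zeta,i)$ carries a linear order.
\end{itemize}
Each coordinate has at most $\lambda^+$ possible values. The support of an embedding is that of its domain, and the support of a linear order is its field. For a value $w$, $w\rest\delta$ is its restriction to the nodes or ordinals below $\delta$.
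\end{nota}

\begin{defin}
Conditions $p^1,p^2,p^3\in\PP$ are \emph{aligned} along $\delta_1<\delta_2<\delta_3$ if the following hold for all $c\ne d$:
\begin{enumerate}
\item The values of $p^1$ have support inside $\delta_2$, and those of $p^2$ inside $\delta_3$.
\item If $x\in\dom(p^c)\cap\dom(p^d)$, then $p^c(x)\rest\delta_c=p^d(x)\rest\delta_d$, and this common value has support inside $\delta_1$.
\item If $\zeta$ is odd and $(\zeta,\eta),(\zeta,\rho)$ are distinct members of $\dom(p^c)\cap\dom(p^d)$, then $\eta\cap\rho\subseteq\delta_1$.
\end{enumerate}
\end{defin}

\begin{remark}\label{orders}
At an even stage, aligned conditions have a common extension. Indeed, the orders at a given coordinate meet in a common suborder, and in each cut of that suborder we can put their new points in consecutive blocks. The blocks can be placed in any order.

In particular, suppose that $\delta_c$ and $\delta_d$ lie in the fields of $p^c(x)$ and $p^d(x)$ and determine the same cut of the common suborder. Then either of them can be made the smaller one. We say in this case that $\delta_c$ and $\delta_d$ are \emph{free at $x$}.
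\end{remark}

\begin{lemma}\label{iterate}
Suppose $p^1,p^2,p^3$ are aligned and $r\in\PP_\xi$ extends their restrictions to $\xi$. Then $r,p^1,p^2,p^3$ have a common extension.
\end{lemma}
\begin{proof}
We go through the stages $\zeta\ge\xi$ that occur in some $p^c$, in increasing order. We build a decreasing sequence below $r$, taking unions at limits. On reaching $\zeta$ we have $r_\zeta\in\PP_\zeta$ that extends every $p^c\rest\zeta$.

If $\zeta$ is even, use Remark \ref{orders}. If $\zeta$ is odd and occurs in just one $p^c$, use $p^c(\zeta)$. Otherwise $r_\zeta$ forces that the conditions $p^c(\zeta)$ satisfy the hypotheses of Theorem \ref{columns}. If one of them is missing, we use in its place the common system $R$ with no embeddings. Extend $r_\zeta$ to decide a common extension of these conditions, and append it at stage $\zeta$.
\end{proof}

Aligned conditions are found by the counting argument described in the introduction.

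\begin{lemma}\label{fodor}
For every sequence $(p_\delta)_{\delta<\lambda^+}$ in $\PP$ there is an unbounded $S\subseteq\lambda^+$ such that $p_{\delta_1},p_{\delta_2},p_{\delta_3}$ are aligned along any $\delta_1<\delta_2<\delta_3$ from $S$.

If $x$ is a coordinate of an even stage and $\delta$ lies in the field of $p_\delta(x)$ for every $\delta$, we may also require that any two members of $S$ are free at $x$.
\end{lemma}
\begin{proof}
List without repetition the coordinates that occur as $x_\alpha$, using indices $\alpha<\lambda^+$. For $\delta$ of cofinality $\lambda$, let $h(\delta)$ be the function $\alpha\mapsto p_\delta(x_\alpha)\rest\delta$, defined for those $\alpha<\delta$ with $x_\alpha\in\dom(p_\delta)$. Its domain and the supports of its values are bounded by some $\gamma<\delta$. For each $\gamma$ there are at most $\lambda^{<\lambda}=\lambda$ such functions. By Fodor's lemma, $h$ has a constant value $h^*$ on a stationary set $S$, with a fixed bound $\gamma$.

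Thin out $S$ so that, for $\delta<\delta'$ in $S$, the indices of the coordinates of $p_\delta$ and the supports of its values lie below $\delta'$. Then a coordinate common to $p_\delta$ and $p_{\delta'}$ has its index in $\dom(h^*)$. Remove an initial segment so that $\min S$ exceeds $\gamma$ and bounds $\eta\cap\rho$ for all distinct branches that occur in these coordinates. This gives the first statement.

For the second, note that a small linear order has at most $\lambda$ cuts, and thin out $S$ once more.
\end{proof}

\begin{cor}\label{cc}
Each $\PP_\zeta$ is $(<\lambda)$-closed and $\lambda^+$-c.c. For $\zeta>0$ it forces $2^\lambda=2^{\lambda^+}=\theta$.
\end{cor}
\begin{proof}
The chain condition follows from Lemmas \ref{iterate} and \ref{fodor}, applied within $\PP_\zeta$. Counting names gives $2^{\lambda^+}\le\theta^{\lambda^+}=\theta$. The orders $<_{0,i}$ have distinct restrictions to $\lambda$, so $2^\lambda\ge\theta$.
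\end{proof}

\subsection{Lower bounds}

Fix a generic $\mathbf G\subseteq\PP$, and let $V_\zeta=V[\mathbf G\cap\PP_\zeta]$. By the chain condition, each subset of $\lambda^+$ in $V[\mathbf G]$ belongs to some $V_\zeta$ with $\zeta<\lambda^{++}$.

The first lemma will apply to all unstable theories.

\begin{lemma}\label{op}
Let $\zeta<\lambda^{++}$ be even, and let $E\in V_\zeta$ be a binary relation on $\lambda^+$. In $V[\mathbf G]$ there is no $g:\lambda^+\to\lambda^+$ such that, for all distinct $\alpha$ and $\beta$, $\alpha<_{\zeta,0}\beta$ if and only if $g(\alpha)\mathrel{E}g(\beta)$.
\end{lemma}
\begin{proof}
Suppose that $p$ forces $\dot g$ to be such a map, where $\dot E$ is a $\PP_\zeta$-name. For each $\delta$, choose an extension $p_\delta$ of $p$ that decides a value $v_\delta$ for $\dot g(\delta)$ and has $\delta$ in the field at $(\zeta,0)$. By Lemma \ref{fodor}, choose $\delta_1<\delta_2<\delta_3$ such that the three conditions are aligned and $\delta_1,\delta_2$ are free at $(\zeta,0)$.

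By Lemma \ref{iterate}, some $r\in\PP_\zeta$ extends their restrictions to $\zeta$. We may assume that $r$ decides whether $v_{\delta_1}\mathrel{\dot E}v_{\delta_2}$. At stage $\zeta$, choose a common extension in which $\delta_1<_{\zeta,0}\delta_2$ has the opposite truth value. A second use of Lemma \ref{iterate} gives a condition that forces a contradiction.
\end{proof}

The second lemma is where the hexagon is used. Call a relation $E$ \emph{triangle-free} if there are no $a,b,c$, distinct or not, with $a\mathrel{E}b\mathrel{E}c\mathrel{E}a$.

\begin{lemma}\label{hexagon}
In $V[\mathbf G]$, let $E$ be a triangle-free relation on $\lambda^+$. There are at most $\lambda^+$ indices $i<\theta$ for which some $g:\lambda^+\to\lambda^+$ satisfies
\[\alpha<_{0,i}\beta\ \Longrightarrow\ g(\alpha)\mathrel{E}g(\beta).\]
\end{lemma}
\begin{proof}
Suppose that $p$ forces $\dot E$ to be a counterexample. In $V$ there is then a set $I\subseteq\theta$ of size $\lambda^{++}$ such that, for each $i\in I$, some extension $p_i$ of $p$ forces a name $\dot g_i$ to be such a map.

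Fix $i\in I$. For each $\delta$, choose an extension of $p_i$ that decides $\dot g_i(\delta)$ and has $\delta$ in the field at $(0,i)$. Lemma \ref{fodor} gives ordinals $\delta_1<\delta_2<\delta_3$, values $v_1,v_2,v_3<\lambda^+$, and extensions $q_i^1,q_i^2,q_i^3$ of $p_i$ such that:
\begin{enumerate}
\item $q_i^1,q_i^2,q_i^3$ are aligned along $\delta_1<\delta_2<\delta_3$.
\item Any two of the $\delta_c$ are free at $(0,i)$.
\item $q_i^c$ forces $\dot g_i(\delta_c)=v_c$.
\end{enumerate}
Let $\Gamma_i=\bigcup_c\dom(q_i^c)$. Since $(\lambda^+)^{<\lambda}=\lambda^+$, we may shrink $I$, keeping its size, so that:
\begin{enumerate}
\item[(4)] The $\delta_c$ and the $v_c$ do not depend on $i$.
\item[(5)] The sets $\Gamma_i$ form a $\Delta$-system with root $\Gamma$, and $(0,i)\notin\Gamma$ for $i\in I$.
\item[(6)] For each $c$, the restriction of $q^c_i$ to $\Gamma$, including its domain, does not depend on $i$.
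\end{enumerate}

Choose distinct $i,j,k\in I$ and put
\[p^1=q^1_i\cup q^1_k,\qquad p^2=q^2_i\cup q^2_j,\qquad p^3=q^3_j\cup q^3_k.\]
In each union the two conditions agree on their common coordinates, by (5) and (6). So at every odd stage that they share they have the same system, and the union is a condition.

We check that $p^1,p^2,p^3$ are aligned. The first clause is clear. For $c\ne d$, exactly one $m\in\{i,j,k\}$ is used in both $p^c$ and $p^d$. Let $x\in\dom(p^c)\cap\dom(p^d)$. Either $x$ belongs to both $\dom(q^c_m)$ and $\dom(q^d_m)$, or it belongs to two different sets among $\Gamma_i,\Gamma_j,\Gamma_k$. In the second case $x\in\Gamma$, so by (6) it again belongs to both domains. Hence $p^c(x)=q^c_m(x)$ and $p^d(x)=q^d_m(x)$. The other two clauses now follow from (1) for $m$.

By (5), each of $(0,i)$, $(0,j)$, $(0,k)$ occurs only in the conditions with the same subscript. By (2) and Remark \ref{orders}, the three conditions have a common extension at stage $0$ in which
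\[\delta_1<_{0,i}\delta_2,\qquad \delta_2<_{0,j}\delta_3,\qquad \delta_3<_{0,k}\delta_1.\]
Lemma \ref{iterate} extends this to a condition below $p^1,p^2,p^3$. By (3), that condition forces $v_1\mathrel{\dot E}v_2$ through $\dot g_i$, $v_2\mathrel{\dot E}v_3$ through $\dot g_j$, and $v_3\mathrel{\dot E}v_1$ through $\dot g_k$. This is a contradiction.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Assume $\lambda=\lambda^{<\lambda}>\aleph_0$, $2^\lambda=\lambda^+$ and $\theta=2^{\lambda^+}>\lambda^{++}$. The forcing $\PP$ is $(<\lambda)$-closed and $\lambda^+$-c.c. It forces $2^\lambda=\theta$ and the following for every complete $T$ with $|T|<\lambda$.
\begin{enumerate}
\item If $T$ is stable, then $\univ(\lambda^+,T)=1$.
\item If $T$ is unstable and $\NSOP_3$, then $\univ(\lambda^+,T)=\lambda^{++}$.
\item If $T$ has $\SOP_3$, then $\univ(\lambda^+,T)=2^\lambda$.
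\end{enumerate}
\end{theorem}
\begin{proof}
The first assertions are Corollary \ref{cc}. Work in $V[\mathbf G]$. As $\PP$ is $(<\lambda)$-closed, we still have $\lambda^{<\lambda}=\lambda$, and we may assume $T\in V$.

(1) Since $(\lambda^+)^{|T|}=\lambda^+$, the theory is stable in $\lambda^+$. So it has a saturated model of that cardinality \cite[III.3.12]{shbook}.

(2) By Fact \ref{collapse}, $T$ is $\NSOP_1$. For each odd $\zeta$ with $T_\zeta=T$, let $U^\zeta$ be the model added by Corollary \ref{embed}. Any model of $T$ with universe $\lambda^+$ lies in $V_\zeta$ for one such $\zeta$. There it embeds into an elementary extension of $C_\zeta$ of cardinality $\lambda^+$, so into some $H^\eta$. Hence it embeds into $U^\zeta$, and $\univ(\lambda^+,T)\le\lambda^{++}$.

For the reverse inequality, a universal family of size at most $\lambda^+$ would embed jointly into a single universal model $U$ with universe $\lambda^+$. Choose an even $\zeta$ with $U\in V_\zeta$, and let $\varphi(x,y)$ have the order property. By compactness, some model of cardinality $\lambda^+$ contains tuples $a_\alpha$ such that $\varphi(a_\alpha,a_\beta)$ holds exactly when $\alpha<_{\zeta,0}\beta$. An embedding of this model into $U$ contradicts Lemma \ref{op}, once tuples of $U$ are coded by ordinals.

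(3) There are at most $2^{\lambda^+}=\theta$ models of cardinality $\lambda^+$ up to isomorphism, which gives the upper bound. Let $\varphi$ witness $\SOP_3$. For each $i<\theta$, choose a model $N_i$ of cardinality $\lambda^+$ with tuples $a_\alpha$ such that $\alpha<_{0,i}\beta$ implies $\varphi(a_\alpha,a_\beta)$.

In any model $U$ of $T$, the formula $\varphi$ defines a triangle-free relation on tuples. By Lemma \ref{hexagon}, if $U$ has cardinality $\lambda^+$, then $N_i$ embeds into $U$ for at most $\lambda^+$ indices $i$. As $\theta>\lambda^+$, a universal family must have $\theta$ members.
\end{proof}

\begin{remark}
Fact \ref{collapse} is used only to make the three cases exhaustive. Without it, the proof gives the theorem with $\NSOP_1$ in clause (2).
\end{remark}

\begin{cor}\label{countable}
If ZFC is consistent, then so is ZFC together with CH, $2^{\aleph_1}=\aleph_4$, and the statement that a countable complete theory $T$ is $\NSOP_3$ if and only if $\univ(\aleph_2,T)<2^{\aleph_1}$.
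\end{cor}
\begin{proof}
Start from GCH and add $\aleph_4$ Cohen subsets of $\aleph_2$. Then apply Theorem \ref{main} with $\lambda=\aleph_1$.
\end{proof}

\section{Future work}

In our model the unstable $\NSOP_3$ theories have no universal model in $\lambda^+$, because of the linear orders added at late stages. So we ask whether the first two cases can be merged.

\begin{question}
Is it consistent that $\lambda^{<\lambda}=\lambda$ and that a theory of cardinality less than $\lambda$ has a universal model in $\lambda^+$ exactly when it is $\NSOP_3$?
\end{question}

Lemma \ref{hexagon} rests on closing a cycle of length three. Longer cycles might separate the higher levels of the hierarchy.

\begin{question}
Is there a model in which some theories with $\SOP_3$ have small universal families at $\lambda^+$, and these theories can be described syntactically?
\end{question}

Finally, the proof of Theorem \ref{cube} uses compactness in an essential way, while the chain condition of \cite{gm} does not.

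\begin{question}
Is every abstract elementary class with a monster model and a simple independence relation, in the sense of \cite{gm}, amenable?
\end{question}

\begin{thebibliography}{Sh90b}

\bibitem[Ch26]{che} A. Chernikov, \emph{$\SOP_2=\SOP_3$}, preprint, arXiv:2608.13291, 2026.

\bibitem[DS04]{ds614} M. D\v{z}amonja and S. Shelah, \emph{On the existence of universal models}, Arch. Math. Logic \textbf{43} (2004), 901--936.

\bibitem[DS06]{ds710} M. D\v{z}amonja and S. Shelah, \emph{On properties of theories which preclude the existence of universal models}, Ann. Pure Appl. Logic \textbf{139} (2006), 280--302.

\bibitem[GIL02]{gil} R. Grossberg, J. Iovino and O. Lessmann, \emph{A primer of simple theories}, Arch. Math. Logic \textbf{41} (2002), 541--580.

\bibitem[GM21]{gm} R. Grossberg and M. Mazari-Armida, \emph{Simple-like independence relations in abstract elementary classes}, Ann. Pure Appl. Logic \textbf{172} (2021), 102971.

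\bibitem[KR20]{kr1} I. Kaplan and N. Ramsey, \emph{On Kim-independence}, J. Eur. Math. Soc. \textbf{22} (2020), 1423--1474.

\bibitem[KR21]{kr2} I. Kaplan and N. Ramsey, \emph{Transitivity of Kim-independence}, Adv. Math. \textbf{379} (2021), 107573; arXiv:1901.07026.

\bibitem[KS92]{ks} M. Kojman and S. Shelah, \emph{Nonexistence of universal orders in many cardinals}, J. Symbolic Logic \textbf{57} (1992), 875--891.

\bibitem[Me90]{mek} A. Mekler, \emph{Universal structures in power $\aleph_1$}, J. Symbolic Logic \textbf{55} (1990), 466--477.

\bibitem[Mu22]{mut} S. Mutchnik, \emph{On $\NSOP_2$ theories}, arXiv:2206.08512.

\bibitem[Sh90a]{shbook} S. Shelah, \emph{Classification theory and the number of nonisomorphic models}, second edition, North-Holland, 1990.

\bibitem[Sh90b]{sh175a} S. Shelah, \emph{Universal graphs without instances of CH: revisited}, Israel J. Math. \textbf{70} (1990), 69--81.

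\bibitem[Sh93]{sh457} S. Shelah, \emph{The universality spectrum: consistency for more classes}, in Combinatorics, Paul Erd\H{o}s is eighty, Vol.~1, Bolyai Society, 1993; arXiv:math/9412229.

\bibitem[Sh96]{sh500} S. Shelah, \emph{Toward classifying unstable theories}, Ann. Pure Appl. Logic \textbf{80} (1996), 229--255.

\bibitem[Sh16]{sh1029} S. Shelah, \emph{No universal group in a cardinal}, Forum Math. \textbf{28} (2016), 573--585.

\bibitem[Sh21]{sh1164} S. Shelah, \emph{Universality: new criterion for non-existence}, arXiv:2108.06727.

\end{thebibliography}

\end{document}
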